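# The Lasota–Yorke theorem in all dimensions: analytic maps, random perturbations, and a $C^\infty$ counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every piecewise real-analytic expanding map, in any dimension, satisfies a Lasota–Yorke inequality. No assumption is made on the strength of the expansion or on the complexity of the discontinuities. Such a map therefore has a finite, nonzero number of ergodic absolutely continuous invariant measures, each exponentially mixing up to a period. We then prove that a Lasota–Yorke inequality automatically persists under a broad class of random perturbations. This gives stochastic stability, convergence of Ulam's method, and the classification of stationary measures by pseudo-orbits for all these maps. Finally, we construct a piecewise $C^\infty$ expanding map with finitely many rectangular pieces and no absolutely continuous invariant probability measure.

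## 1. Introduction

Let $X=\mathbb T^d$, with Lebesgue measure $m$. A *piecewise analytic expanding map* $T$ of $X$ is given by finitely many disjoint open sets $U_i$ with the following properties.

* The set $S=X\setminus\bigcup_i U_i$ is contained in a finite union of compact subsets of real-analytic submanifolds of codimension one.
* $T|_{U_i}$ extends to a real-analytic map $T_i$ on a neighbourhood of $\overline{U_i}$.
* $\Lambda:=\min_i\min_{x\in \overline{U_i}}\|DT_i(x)^{-1}\|^{-1}>1$.

Each boundary hypersurface is nonsingular, but they may intersect and be tangent in any way. Piecewise $C^r$ expanding maps are defined in the same manner. Maps of a bounded region of $\mathbb R^d$ are included: place the region in a torus, cut its complement into small pieces, and send these into the region by homotheties of ratio 2.

The transfer operator of $T$ is
$$Lh(y)=\sum_{x\notin S,\ Tx=y}\frac{h(x)}{|\det DT(x)|}.$$
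It is a *Markov operator*: it is positive on $L^1$ and preserves integrals. We write *acim* for absolutely continuous invariant probability measure. A *Lasota–Yorke inequality* on a Banach space $(\mathcal B,\|\cdot\|)$ contained in $L^1$ is an estimate
$$\|L^nh\|\le C\tau^n\|h\|+C\|h\|_1\qquad(n\ge0),\qquad \tau<1. \tag{LY}$$

Bahsoun, Hu and Vaienti [BHV] showed that the ergodic stationary measures of a small random perturbation of $T$ correspond to the classes of acims that pseudo-orbits cannot leave. They assume a Lasota–Yorke inequality for $T$ and a uniform one for the perturbations. These two hypotheses are the main obstacle in the multidimensional theory. We prove both for analytic maps, and we show that the theory fails for $C^\infty$ maps.

### Previous results

*Existence.* In dimension one, every piecewise $C^2$ expanding map has an acim [LY]. In higher dimensions, the general theorems require the expansion to dominate some measure of the geometry or complexity of $S$ [GB, Sa, Th, Liv]. Such a condition holds generically [Co2]. Without it, existence was known for two classes:

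* piecewise analytic maps of the **plane** (Buzzi [Bu1], Tsujii [Ts1]);
* piecewise **affine** maps in any dimension (Tsujii [Ts3]).

*Counterexamples.* For each **finite** $r$, Tsujii [Ts2] constructed piecewise $C^r$ expanding maps with singular ergodic behaviour. Buzzi [Bu2] constructed such maps with no acim. To my knowledge, the analytic case in dimension $d\ge3$ and the $C^\infty$ case have remained open since these papers.

*Noise.* Inequality (LY) usually comes from a high iterate of $T$, whereas noise acts at every step. Blank and Keller [BK] showed that this can destroy stochastic stability. In dimension one, they proved stability under a random-walk condition, and they proved Ulam's conjecture [U] without the slope restriction of Li [Li]. The multidimensional results [Co1, DZ, CF] impose further conditions on the expansion or the discontinuities.

### New results

For $0<\alpha<1$ put
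$$\omega_h(z)=\|h(\cdot+z)-h\|_1,\qquad [h]_\alpha=\int_{\mathbb R^d}\frac{\omega_h(z)}{|z|^{d+\alpha}}\,dz,\qquad \|h\|_\alpha=\|h\|_1+[h]_\alpha .$$
This is the norm of the Sobolev space $W^{\alpha,1}$, which is dense and compactly embedded in $L^1$.

**Theorem A.** *Let $T$ be a piecewise analytic expanding map in any dimension. For every $\alpha\in(0,1)$ and $\tau\in(\Lambda^{-\alpha},1)$, inequality (LY) holds on $W^{\alpha,1}$. The essential spectral radius of $L$ on this space is at most $\Lambda^{-\alpha}$.*

*The map $T$ has finitely many ergodic acims $\mu_1,\dots,\mu_l$, with $l\ge1$. Their densities lie in every $W^{\alpha,1}$, and their basins cover almost all of $X$. Each is exponentially mixing for Hölder observables, up to a finite period.*

The bound $\Lambda^{-\alpha}$ is sharp. For $Tx=2x$ and $|z|<2^{-\alpha}$, the function $\sum_{n\ge0} z^ne^{2\pi i2^nx_1}$ is an eigenfunction in $W^{\alpha,1}$ with eigenvalue $z$.

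The next theorem is abstract and does not use analyticity.

**Theorem B.** *Let a Markov operator $L$ satisfy (LY) on a Banach space $\mathcal B\subset L^1$ with $\|\cdot\|_1\le\|\cdot\|$. Let $K_t$ be a family of Markov operators, indexed by positive numbers $t$, with the following properties.*

* **(K1)** *$\|K_th\|\le C\|h\|$ and $\|K_th-h\|_1\le Ct\|h\|$ for $h\in\mathcal B$.*
* **(K2)** *$\|K_th\|\le Ct^{-1}\|h\|_1$ for $h\in L^1$.*
* **(K3)** *For every $\eta>0$ there is $p\in(0,1)$ such that each $K_t$ can be written as $pK_t'+(1-p)K_t''$, where $K_t',K_t''$ are Markov and $\|K_t'h-h\|_1\le\eta t\|h\|$ for $h\in\mathcal B$.*

*Then, for small $t$, the operators $K_tL$ satisfy (LY) with constants independent of $t$.*

Condition (K3) says that, with positive probability, the noise is much smaller than its nominal size. It cannot be dropped, as the example in [BK, §2.2] shows.

We apply Theorem B to $P_\varepsilon=K_\varepsilon L$ in two cases.

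* **Additive noise.** $K_\varepsilon h=h*q_\varepsilon$, with $q_\varepsilon=\varepsilon^{-d}q(\cdot/\varepsilon)$. Here $q$ is a compactly supported probability density of bounded variation on $\mathbb R^d$, and $0\in\operatorname{supp}q$.
* **Ulam's method.** $1/\varepsilon$ is an integer, and $K_\varepsilon$ averages over the grid cubes $Q_i$ of side $\varepsilon$. The fixed densities of $P_\varepsilon$ correspond to the stationary vectors of the matrix $m(Q_i\cap T^{-1}Q_j)/m(Q_i)$.

An *$\varepsilon$-pseudo-orbit* is a sequence $x_0,\dots,x_n$, $n\ge1$, with $x_k\notin S$ and $|x_{k+1}-Tx_k|<\varepsilon$ for $k<n$. Let $\Sigma_i=\operatorname{supp}\mu_i$, and let $O_i^\varepsilon$ be the set of endpoints of $\varepsilon$-pseudo-orbits starting in $\Sigma_i$. Write $i\to j$ if $O_i^\varepsilon$ meets $\Sigma_j$ for every $\varepsilon>0$. This is a preorder (see §6). Following [BHV], the equivalence class of $i$ is a *least element* if $i\to j$ implies $j\to i$.

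**Theorem C.** *Let $T$ be any piecewise analytic expanding map, let $P_\varepsilon$ be either perturbation above, and let $\alpha\in(0,1)$. The following hold for all small $\varepsilon$.*

1. *$P_\varepsilon$ satisfies (LY) on $W^{\alpha,1}$, uniformly in $\varepsilon$.*
2. *$P_\varepsilon$ has stationary densities. Each of them is within $L^1$-distance $C_\alpha\varepsilon^\alpha$ of a $T$-invariant density. In particular, if the acim is unique, they converge to its density.*
3. *Suppose the noise is additive, with $q>0$ on the open unit ball and $q=0$ elsewhere. Then the ergodic stationary measures are in bijection with the least elements. The measure associated with the class of $j$ is equivalent to $m|_{O_j^\varepsilon}$. The set $O_j^\varepsilon$ contains $\Sigma_i$ for $i$ in that class and is disjoint from every other $\Sigma_i$.*

**Theorem D.** *For every $d\ge2$ there is a piecewise $C^\infty$ expanding map of $\mathbb T^d$, whose pieces are finitely many rectangular boxes, that has no acim.*

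### Method

We do not bound the number of pieces of $T^n$ that meet at a point. Instead we follow one orbit and count its record approaches to $S$, after discounting earlier approaches by the expansion. The Noetherian property of analytic germs forces these records to be rare (§3). Only records reduce the size of the ball that can be pulled back along the orbit, and each costs a bounded factor on average (§4).

The resulting estimate is a growth lemma in the spirit of Chernov [Ch]. We convert it into (LY) by an atomic decomposition, a technique used for transfer operators by Arbieto and Smania [AS, Sm]. Noetherian arguments have been used in local dynamics to bound intersection multiplicities [SY]. Theorem D builds on the cut-and-fold mechanism of [Ts2, Bu2].

## 2. Inverse branches

In §§2–4, fix $\alpha\in(0,1)$ and $1<\sigma<\lambda<\Lambda$. Constants $C$ depend only on these numbers and on $T$. Write $x_k=T^kx$ and $J_n=|\det DT^n|$. Complex balls are taken in local Euclidean coordinates.

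By compactness, there is $\delta\in(0,1/4)$ for which the following hold.

**(I)** For $p\in\overline{U_i}$, let $\varphi_{i,p}$ be the local inverse of $T_i$ that sends $T_ip$ to $p$. It extends holomorphically to the complex $\delta$-ball about $T_ip$ and is $\lambda^{-1}$-Lipschitz there. On the real ball, $T_i\circ\varphi_{i,p}=\mathrm{id}$ and $\log|\det D\varphi_{i,p}|$ is $C$-Lipschitz.

**(II)** There are finitely many closed balls $V_a$ and real-analytic functions $g_a$, with $0<|\nabla g_a|\le1$ on $V_a$. Each $g_a$ extends holomorphically, with derivative bounded by $C$, to the complex $\delta$-ball about every point of $V_a$. For every $y\in S$ there is an $a$ with $g_a(y)=0$ and $B(y,\delta)\subset V_a$.

Define
$$D(x)=\min\big(\{\delta\}\cup\{|g_a(x)|:x\in V_a\}\big).$$
By (II), $D(x)\le\operatorname{dist}(x,S)$. The set $\{D=0\}$ is null, and almost every orbit avoids it.

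We need one volume estimate. Let $r$ be a power of 2 with $r\le R\le\delta$, and let $P$ be a cube of side at most $R$. The dyadic cubes $Q$ of side $r$ that meet $P\cap\{D<\min(2r,\delta)\}$ satisfy
$$\sum m(Q)\le C\,rR^{d-1}. \tag{1}$$
To see this, cover each $V_a$ by finitely many boxes, on each of which some partial derivative of $g_a$ is bounded away from zero. Within such a box, each column of $r$-cubes in that direction contains only boundedly many cubes meeting $\{|g_a|<2r\}$.

**Lemma 1.** *Suppose $0<\rho\le\delta$ and $\rho\le\sigma^{n-k}D(x_k)$ for $0\le k<n$. Then there is a $\lambda^{-n}$-Lipschitz map $\varphi_x:B(x_n,\rho)\to X$ with $\varphi_x(x_n)=x$ and $T^n\circ\varphi_x=\mathrm{id}$. The function $\log J_n\circ\varphi_x$ is $C$-Lipschitz. Two such maps, associated with different preimages of the same point, differ at every point of their common domain.*

*Proof.* Let $x_k\in U_{i_k}$. By backward induction on $k$, the composition $\varphi_{i_k,x_k}\circ\dots\circ\varphi_{i_{n-1},x_{n-1}}$ sends $B(x_n,\rho)$ into $B(x_k,\lambda^{k-n}\rho)$. This ball avoids $S$, so it lies in $U_{i_k}$. Taking $k=0$ defines $\varphi_x$. The distortion bound follows from (I) by summing a geometric series.

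If two inverse branches agree at a point, they agree near it, because $T^n$ is a local diffeomorphism there. Their coincidence set is thus open and closed in a ball. It omits the centre, so it is empty. ∎

## 3. Record approaches are rare

This is the only section in which analyticity is essential.

**Lemma 2.** *Let $H_1,H_2,\dots$ be germs of real-analytic functions at $p\in\mathbb R^d$. Suppose each Taylor coefficient of $H_k$ at $p$ tends to $0$ as $k\to\infty$. Then there are $s<k$ such that*
$$|H_k|\le\max_{j\le s}|H_j|\quad\text{on a neighbourhood of }p.$$

*Proof.* The ring $\mathcal O$ of analytic germs at $p$ is a Noetherian local ring. Let $\mathfrak m$ be its maximal ideal. The ideal $I$ generated by all the $H_k$ is generated by $H_1,\dots,H_s$ for some $s$. Put $H=\max_{j\le s}|H_j|$. Near $p$, every element of $I$ is $O(H)$, and every element of $\mathfrak mI$ is $o(H)$.

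The Artin–Rees lemma [AM, Cor. 10.10] gives an integer $M$ with $I\cap\mathfrak m^M\subset\mathfrak mI$. Choose $F_1,\dots,F_e\in I$ whose images form a basis of the image of $I$ in the finite-dimensional space $\mathcal O/\mathfrak m^M$. By hypothesis, the image of $H_k$ in this space tends to zero. Hence
$$H_k=\sum_jc_{kj}F_j+G_k,\qquad c_{kj}\to0,\qquad G_k\in I\cap\mathfrak m^M\subset\mathfrak mI.$$
Fix $k>s$ so large that $|\sum_j c_{kj}F_j|\le H/2$ near $p$. On a smaller neighbourhood, $|G_k|\le H/2$ as well. ∎

The lemma is false for smooth germs, as $H_k(x)=\exp(-1/(kx^2))$ shows.

**Proposition 3.** *For every $\theta>0$, the following holds for all large $N$. Let $x_0,\dots,x_{N-1}$ be an orbit segment avoiding $S$, and let $A\subset\{0,\dots,N-1\}$. Suppose that $D(x_n)<1/N$ for $n\in A$, and that $\sigma^{-n}D(x_n)$ is strictly decreasing on $A$. Then $|A|\le\theta N$.*

*Proof.* Suppose there are counterexamples along a sequence $N\to\infty$.

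*Choice of a time origin.* In each counterexample, choose $n_N\in[0,N-1]$ maximizing
$$|A\cap[0,n]|-\theta(n+1)/2 .$$
The maximum exceeds $\theta N/2$, so $n_N\to\infty$. Put $y_k^N=x_{n_N-k}$ and $B_N=\{k\ge0:n_N-k\in A\}$. Maximality gives
$$|B_N\cap[0,k)|\ge\theta k/2\qquad(1\le k\le n_N). \tag{2}$$

*Passage to a limit.* Take a diagonal subsequence along which, for each fixed $k$:

* $y_k^N$ converges to a point $p_k$;
* $y_k^N$ eventually lies in a fixed piece $U_{i_k}$;
* whether $k\in B_N$ is eventually independent of $N$.

Let $B$ be the set of $k$ that eventually belong to $B_N$. It is infinite by (2). For each $k\in B$ we may also assume that, eventually, $y_k^N\in V_{a_k}$ and $D(y_k^N)=|g_{a_k}(y_k^N)|$ for a fixed index $a_k$. Since $D(y_k^N)<1/N$, we get $g_{a_k}(p_k)=0$.

By continuity, $T_{i_k}p_k=p_{k-1}$. So the maps
$$\Phi_k=\varphi_{i_k,p_k}\circ\dots\circ\varphi_{i_1,p_1}$$
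are holomorphic and $\lambda^{-k}$-Lipschitz on the complex $\delta$-ball about $p_0$, with $\Phi_k(p_0)=p_k$. By uniqueness of local inverses, $\Phi_k(y_0^N)=y_k^N$ for each fixed $k$ and all large $N$.

*The contradiction.* For $k\in B$ put $H_k=\sigma^k\,g_{a_k}\circ\Phi_k$. On the complex $\delta$-ball about $p_0$ we have $|H_k|\le C(\sigma/\lambda)^k$. By Cauchy's estimates, Lemma 2 applies to the sequence $(H_k)_{k\in B}$. Thus some $k\in B$, other than the smallest, satisfies
$$|H_k|\le\max_{j\in B,\ j<k}|H_j|\quad\text{near }p_0.$$
But for large $N$ the point $y_0^N$ lies in this neighbourhood, and monotonicity on $A$ gives
$$|H_k(y_0^N)|=\sigma^kD(y_k^N)>\sigma^jD(y_j^N)=|H_j(y_0^N)|$$
for every $j\in B$ with $j<k$. This is a contradiction. ∎

## 4. Proof of Theorem A

### 4.1 A growth estimate

For $t>0$, let $\langle t\rangle$ be the largest integer power of 2 not exceeding $t$. Let $r$ be a power of 2, and let the orbit of $x$ avoid $\{D=0\}$. Define $\rho_k=\rho_k(x,r)$ by $\rho_0=r$ and
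$$\rho_{k+1}=\begin{cases}\sigma\rho_k&\text{if }D(x_k)\ge\rho_k,\\ \sigma\langle D(x_k)\rangle&\text{if }D(x_k)<\rho_k.\end{cases}$$
In the second case, call $k$ a *cut*. Let $A_N(x,r)$ be the set of cuts in $[0,N)$.

Since $\rho_{k+1}\le\sigma\min(\rho_k,D(x_k))$, we have
$$\rho_n\le\sigma^nr,\qquad \rho_n\le\sigma^{n-k}D(x_k)\quad(k<n). \tag{3}$$

The process restarts at each cut. If $n$ is a cut and $r'=\langle D(x_n)\rangle$, then $0$ is not a cut for $(x_n,r')$, and $\rho_j(x_n,r')=\rho_{n+j}(x,r)$ for all $j\ge1$.

**Lemma 4.** *There is $C_1\ge1$ with the following property. Let $N\ge1$, let $Q$ be a dyadic cube of side $r\le\delta\sigma^{-N}$, and let $A\subset\{0,\dots,N-1\}$. Then*
$$\int_{\{x\in Q:\,A_N(x,r)=A\}}\rho_N(x,r)^{-\alpha}\,dx\le C_1^{|A|}(\sigma^Nr)^{-\alpha}m(Q).$$

*Proof.* We use induction on $|A|$, for all $N$ and $Q$ at once. If $A$ is empty, then $\rho_N=\sigma^Nr$ on the domain of integration, and the bound is clear.

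Otherwise put $n=\min A$, $R=\sigma^nr$ and $A'=(A\setminus\{n\})-n$. Let $E$ be the set of $x\in Q$ whose first cut is $n$. Define
$$F(y)=\rho_{N-n}(y,\langle D(y)\rangle)^{-\alpha}$$
if $D(y)<R$ and $A_{N-n}(y,\langle D(y)\rangle)=A'$, and $F(y)=0$ otherwise. By the restart property, the integral to be estimated equals
$$\int_EF\circ T^n\,dm=\int F\cdot L^n1_E\,dm .$$

For $x\in E$ and $k<n$ we have $D(x_k)\ge\sigma^kr$. So Lemma 1 applies with $\rho=R$. The resulting inverse branch takes values in $B(x,r)$, which lies in the concentric cube $3Q$. Bounded distortion and the last assertion of Lemma 1 give
$$L^n1_E(y)\le C\,L^n1_{3Q}(y')\qquad\text{whenever }|y-y'|<R.$$
Partition $X$ into equal cubes $P$ of diameter less than $R$ and side comparable to $R$. Integrating over $y'\in P$ and summing, we get
$$\sum_PR^d\sup_PL^n1_E\le C\int L^n1_{3Q}\,dm\le C\,m(Q). \tag{4}$$

Next fix $P$, and split it according to the value $r'=\langle D(y)\rangle\le R$. Cover each part by dyadic cubes of side $r'$. The induction hypothesis applies to these cubes, because $\sigma^{N-n}r'\le\sigma^Nr\le\delta$. By (1),
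$$\int_PF\,dm\le\sum_{r'\le R}Cr'R^{d-1}\,C_1^{|A|-1}(\sigma^{N-n}r')^{-\alpha}\le C\,C_1^{|A|-1}(\sigma^Nr)^{-\alpha}R^d .$$
The sum runs over powers of 2, and it converges because $\alpha<1$.

Combining this with (4) bounds the integral by $C\,C_1^{|A|-1}(\sigma^Nr)^{-\alpha}m(Q)$, where $C$ does not depend on $C_1$. Take $C_1\ge C$. ∎

Fix $\eta>0$. Choose $\theta>0$ so small that
$$\sum_{s\le\theta N}\binom Ns C_1^s\le e^{\eta N}\quad\text{for all }N.$$
Let $N$ be large, and suppose $\sigma^Nr\le\min(\delta,1/N)$.

By (3), every cut $k<N$ satisfies $D(x_k)<1/N$. Also, if $j<k$ are cuts, then $D(x_k)<\rho_k\le\sigma^{k-j}D(x_j)$. Proposition 3 therefore gives $|A_N(x,r)|\le\theta N$. Summing Lemma 4 over the possible sets of cuts yields
$$\int_Q\rho_N(x,r)^{-\alpha}\,dx\le e^{\eta N}(\sigma^Nr)^{-\alpha}m(Q) \tag{5}$$
for every dyadic cube $Q$ of side $r$.

### 4.2 The image of a cube

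Keep $N$ and $Q$ as in (5). Put $u=L^N1_Q$ and
$$\rho^*(x)=\min\{\rho_N(x,r),\ \sigma^N\operatorname{dist}(x,\partial Q)\}.$$
Suppose $x\in Q$, $T^Nx=y$ and $|z|<\rho^*(x)$. By (3) and Lemma 1, the point $x'=\varphi_x(y+z)$ is a preimage of $y+z$ lying in $Q$, and
$$J_N(x')^{-1}\ge(1-C|z|)\,J_N(x)^{-1}.$$
Different preimages $x$ of $y$ give different points $x'$. Hence, for almost every $y$,
$$\big(u(y)-u(y+z)\big)_+\le\sum_{x\in Q,\ T^Nx=y}\frac{\min(1,C|z|)+1_{\{|z|\ge\rho^*(x)\}}}{J_N(x)}.$$
The integral of the left side in $y$ is $\omega_u(z)/2$. Integrating first in $y$ and then against $|z|^{-d-\alpha}dz$, we obtain
$$[u]_\alpha\le C\,m(Q)+C\int_Q\rho^*(x)^{-\alpha}\,dx .$$
Now $\int_Q\operatorname{dist}(x,\partial Q)^{-\alpha}dx\le Cr^{-\alpha}m(Q)$ and $\sigma^Nr\le1$. So (5) gives
$$[L^N1_Q]_\alpha\le Ce^{\eta N}\sigma^{-\alpha N}r^{-\alpha}m(Q), \tag{6}$$
with $C$ independent of $N$.

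### 4.3 General functions

Let $E_j$ denote averaging over dyadic cubes of side $2^{-j}$. Then
$$\|h-E_jh\|_1\le2^{jd}\int_{|z|\le\sqrt d\,2^{-j}}\omega_h(z)\,dz .$$
Summing a geometric series gives
$$\sum_{j\ge0}2^{j\alpha}\|h-E_jh\|_1\le C[h]_\alpha. \tag{7}$$

Choose $j_0=j_0(N)$ so that (6) holds for $r\le2^{-j_0}$. If $j\ge j_0$ and $f$ is constant on dyadic cubes of side $2^{-j}$, then (6) implies
$$[L^Nf]_\alpha\le Ce^{\eta N}\sigma^{-\alpha N}2^{j\alpha}\|f\|_1 .$$
Apply this to each term of the $L^1$-convergent series
$$h=E_{j_0}h+\sum_{j>j_0}(E_j-E_{j-1})h.$$
Using (7), we get
$$[L^Nh]_\alpha\le C(e^{\eta}\sigma^{-\alpha})^N[h]_\alpha+C_N\|h\|_1. \tag{8}$$

The same argument with $N=1$, using Lemma 4 directly in place of (5), shows that $L$ is bounded on $W^{\alpha,1}$.

Given $\tau\in(\Lambda^{-\alpha},1)$, choose $\sigma,\lambda,\eta$ with $e^\eta\sigma^{-\alpha}<\tau$. Then choose $N$ so that the first coefficient in (8) is at most $\tau^N$. Iterating (8), and using $\|Lh\|_1\le\|h\|_1$, proves (LY).

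### 4.4 Ergodic consequences

These follow from (LY) in the standard way. Hennion's theorem [He] says that (LY), together with compactness of the embedding in $L^1$, bounds the essential spectral radius by $\tau$. Letting $\tau\downarrow\Lambda^{-\alpha}$ gives the stated bound.

By (LY) and density, the $L$-orbit of every probability density approaches one fixed compact subset of $L^1$. For any Markov operator with this property, the theorem of Lasota, Li and Yorke [LLY] provides finitely many densities $f_j$, carried by disjoint sets and permuted by $L$, and linear functionals $c_j$, such that
$$\Big\|L^n\Big(h-\sum_jc_j(h)f_j\Big)\Big\|_1\to0\qquad(h\in L^1).$$
The $f_j$ lie in $W^{\alpha,1}$ by (LY) and Fatou's lemma. Their averages over the cycles of the permutation are the densities of the ergodic acims.

The complement $Y$ of the union of the basins is invariant, and it is null for every $\mu_i$ by Birkhoff's theorem. Hence $m(Y)=\int_YL^n1\,dm\to0$.

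Let $\kappa$ be the order of the permutation. The only eigenvalue of $L^\kappa$ of modulus one is $1$, and it is semisimple. The rest of the spectrum lies in a smaller disc. Hölder functions of exponent greater than $\alpha$ are multipliers of $W^{\alpha,1}$, so each $(T^\kappa,f_jm)$ mixes exponentially for Hölder observables. This proves Theorem A. ∎

We record one further consequence of this spectral picture. There are $\gamma<1$ and a Markov projection $\Pi$ onto the fixed space of $L$ such that
$$\Big\|\frac1\kappa\sum_{j=0}^{\kappa-1}L^{n+j}h-\Pi h\Big\|_1\le C\gamma^n\|h\|_\alpha. \tag{9}$$

## 5. Proof of Theorem B

We split a function into a part that is regular at the scale of the noise and a remainder. The noise hardly affects the first part. By (K3), a fixed fraction of the remainder follows the deterministic dynamics long enough to become regular.

Let $C_0\ge1$ be a common constant for (LY), (K1) and (K2). Choose $a>0$, and then $n\ge1$, so that
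$$\frac{aC_0^2}{1-\tau}\le\frac14,\qquad C_0\tau^n\le\frac14,\qquad C_0^2\tau^n\le\frac a8 .$$
Write $P=K_tL$. We use a norm of the type of Peetre's $K$-functional:
$$\|h\|_*=\inf\Big\{\|u\|+\frac at\|v\|_1:\ h=u+v,\ u\in\mathcal B,\ v\in L^1\Big\}.$$
For every Markov operator $K$, telescoping gives
$$\|(KL)^ku-L^ku\|_1\le\sum_{j=1}^k\|(K-I)L^ju\|_1. \tag{10}$$

*The regular part.* Let $u\in\mathcal B$. By (10), (K1) and (LY),
$$\|P^{n+1}u\|_*\le\|L^{n+1}u\|+aC_0\sum_{j=1}^{n+1}\|L^ju\|\le\tfrac12\|u\|+B\|u\|_1, \tag{11}$$
where $B=C_0+aC_0^2(n+1)$.

*The remainder.* Let $v\in L^1$ and $w=Pv$. Then $\|w\|_1\le\|v\|_1$, and $\|w\|\le C_0t^{-1}\|v\|_1$ by (K2). For $t\le a/(8C_0)$, (LY) gives
$$\|L^nw\|\le(C_0^2\tau^nt^{-1}+C_0)\|v\|_1\le\frac a{4t}\|v\|_1.$$
Apply (K3) with $\eta=1/(8nC_0^2)$. Since $\|L^jw\|\le2C_0\|w\|$, inequality (10) gives
$$\|(K_t'L)^nw-L^nw\|_1\le2n\eta C_0^2\|v\|_1=\tfrac14\|v\|_1.$$
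Together, these two estimates give $\|(K_t'L)^nw\|_*\le\frac a{2t}\|v\|_1$.

Put $b=p^n$, which does not depend on $t$. Expanding the product shows that $P^n=b(K_t'L)^n+(1-b)M$ for some Markov operator $M$. Since $\|Mw\|_*\le\frac at\|v\|_1$, we get
$$\|P^{n+1}v\|_*\le\Big(1-\frac b2\Big)\frac at\|v\|_1. \tag{12}$$

*Conclusion.* Let $h=u+v$, so that $\|u\|_1\le\|h\|_1+\|v\|_1$. Take $t$ so small that also $Bt/a\le b/4$. Adding (11) and (12), and taking the infimum over decompositions, we obtain
$$\|P^{n+1}h\|_*\le\Big(1-\frac b4\Big)\|h\|_*+B\|h\|_1. \tag{13}$$

Clearly $\|h\|_*\le\|h\|$. In the other direction, (K1), (K2) and (LY) give
$$\|Ph\|\le2C_0^2\|u\|+C_0t^{-1}\|v\|_1 .$$
So $\|Ph\|\le C'\|h\|_*\le C'\|h\|$, with $C'$ independent of $t$. Iterating (13), we find for $k\ge0$ and $1\le j\le n+1$ that
$$\|P^{k(n+1)+j}h\|\le(C')^j\Big[\Big(1-\frac b4\Big)^k\|h\|+\frac{4B}{b}\|h\|_1\Big].$$
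This is (LY), uniformly in $t$. ∎

## 6. Proof of Theorem C

### Part 1

By Theorems A and B, it suffices to check (K1)–(K3) on $W^{\alpha,1}$ with $t=\varepsilon^\alpha$.

Averaging the inequality $\omega_h(z)\le\omega_h(w)+\omega_h(z-w)$ over $w\in B(z/2,|z|/2)$ gives
$$\omega_h(z)\le C|z|^\alpha[h]_\alpha. \tag{14}$$

*Additive noise.* Convolution with a probability density does not increase $\|\cdot\|_\alpha$. Together with (14), this gives (K1). Since $q$ has bounded variation,
$$\omega_{h*q_\varepsilon}(z)\le C\min(1,|z|/\varepsilon)\|h\|_1,$$
which gives (K2).

For (K3), let $K'$ be the noise obtained by conditioning $q$ on a small ball $B(0,s)$. Take $p=\int_{B(0,s)}q$, which is positive because $0\in\operatorname{supp}q$. By (14), $\|K'h-h\|_1\le Cs^\alpha\varepsilon^\alpha[h]_\alpha$.

*Ulam's method.* Put $f=K_\varepsilon h$. By (14),
$$\|f-h\|_1\le\varepsilon^{-d}\int_{|z|\le\sqrt d\,\varepsilon}\omega_h(z)\,dz\le C\varepsilon^\alpha[h]_\alpha. \tag{15}$$
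Since $f$ is constant on grid cubes,
$$\omega_f(z)\le\frac{|z|}\varepsilon\sum_{i=1}^d\omega_f(\varepsilon e_i)\qquad(|z|\le\varepsilon).$$
Split the integral defining $[f]_\alpha$ at $|z|=\varepsilon$, and use this bound on the inner part. The estimate $\omega_f\le2\|h\|_1$ then gives (K2). The estimate $\omega_f\le\omega_h+C\varepsilon^\alpha[h]_\alpha$, together with (14), gives $[f]_\alpha\le C[h]_\alpha$. With (15), this is (K1).

For (K3), take $K'=K_{\varepsilon/M}$ for a large integer $M$. For $h\ge0$ we have $K_\varepsilon h\ge M^{-d}K'h$, so we may take $p=M^{-d}$. By (15), $\|K'h-h\|_1\le CM^{-\alpha}\varepsilon^\alpha[h]_\alpha$.

### Part 2

By (K2), $P_\varepsilon$ is compact on $L^1$. So the Cesàro averages of the orbit of any density accumulate on stationary densities.

Let $h$ be a stationary density. It lies in $W^{\alpha,1}$ by (K2). Letting $n\to\infty$ in part 1 gives $\|h\|_\alpha\le C$. Hence
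$$\|Lh-h\|_1=\|(I-K_\varepsilon)Lh\|_1\le C\varepsilon^\alpha,$$
and so $\|L^nh-h\|_1\le Cn\varepsilon^\alpha$. By (9),
$$\|h-\Pi h\|_1\le C(n+\kappa)\varepsilon^\alpha+C\gamma^n.$$
Taking $n$ to be a large multiple of $|\log\varepsilon|$ gives the bound $C\varepsilon^\alpha|\log\varepsilon|$. Since $\alpha<1$ is arbitrary, the logarithm can be absorbed.

### Part 3

This argument follows the idea of [BHV]. We give it in full because our function space differs from theirs.

Call a nonempty open set $G$ a *trap* if $B(Tx,\varepsilon)\subset G$ for all $x\in G\setminus S$. Each $O_i=O_i^\varepsilon$ is a trap, and it meets $\Sigma_i$. We claim that
$$\text{a trap that meets }\Sigma_j\text{ contains both }\Sigma_j\text{ and }O_j. \tag{16}$$
Such a trap has positive $\mu_j$-measure. By ergodicity, it contains a point whose orbit avoids $S$ and whose forward iterates are dense in $\Sigma_j$. It contains the $\varepsilon$-balls about these iterates, hence $\Sigma_j$, and hence $O_j$. This proves (16).

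It follows that $\to$ is a preorder. There are finitely many indices, and the sets $O_i^\varepsilon$ shrink as $\varepsilon$ decreases. So, for small $\varepsilon$,
$$i\to j\iff O_i\cap\Sigma_j\ne\emptyset\iff O_i\supset O_j. \tag{17}$$
This proves the last sentence of part 3.

Let $\nu$ be an ergodic stationary measure. It has the density $h(y)=\int q_\varepsilon(y-Tx)\,d\nu(x)$. The set $G_\nu=\{h>0\}$ is the open $\varepsilon$-neighbourhood of $\operatorname{supp}T_*\nu$. If $x\in G_\nu\setminus S$, continuity of $T$ at $x$ gives $Tx\in\operatorname{supp}T_*\nu$. So $G_\nu$ is a trap. Distinct ergodic stationary measures are mutually singular, so their sets $G_\nu$ are disjoint.

By part 2, $G_\nu$ meets some $\Sigma_i$ when $\varepsilon$ is small. Every index leads to a least element. So, by (16) and (17), $G_\nu$ contains $O_j$ for some $j$ in a least element.

Conversely, let $j$ belong to a least element. Cesàro averaging of a density carried by the trap $O_j$ gives a stationary measure carried by $O_j$. Take an ergodic component $\nu$ carried by $O_j$. By the preceding paragraph, $G_\nu\supset O_{j'}$ for some $j'$. Since $m(G_\nu\setminus O_j)=0$, we have $\mu_{j'}(O_j)=1$. Thus $j\to j'$, and so $O_{j'}=O_j$. Hence $\nu$ is equivalent to $m|_{O_j}$.

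By disjointness of the sets $G_\nu$, every ergodic stationary measure arises in this way. By (17), distinct least elements give distinct measures. ∎

When a least element contains several acims, Theorem C does not determine their weights in the zero-noise limit.

## 7. Proof of Theorem D

It suffices to treat $d=2$. For $d>2$, take the product with the doubling map of $\mathbb T^{d-2}$; an acim of the product would project to an acim of the two-dimensional map.

In the construction, a small rectangle is folded many times in one direction. Its coordinates are then exchanged, and the process repeats. A gate forces every surviving orbit to follow the same non-recurrent schedule.

### Parameters

Put $\beta=2^{1/4}$. For $k\ge k_0$, where $k_0$ is large, define
$$a_k=2^{-k}\lfloor2^k(1+1/k)\rfloor,\qquad b_k=4^{-k}a_k=\beta^{-8k}a_k,$$
$$u_k=2^{-k^2/2},\qquad w_k=2^{-k-1}u_{k+1},\qquad v_k=2^{6k}w_k,$$
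$$c_k=2^{1-k}(1+b_{k+1}/2)-2w_k>0 .$$
Direct computation gives
$$(\beta/2)^{8k}v_k=w_k,\qquad v_{k+1}=2^{3k+2}u_k. \tag{18}$$

For large $k_0$, the intervals $I_k=[a_k-k^{-3},a_k+k^{-3}]$ are pairwise disjoint subsets of $(1,\beta)$. Hence all the intervals $\beta^{-i}I_k$, $i\ge0$, are pairwise disjoint. We may also assume that $4^ku_k<k^{-3}/4$ and $v_k<1/4$.

Fix a $C^\infty$ function $\zeta:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to 1 on $[-\frac12,\frac12]$. Put $\zeta_k(x)=\zeta(k^3(x-a_k))$, and define
$$\psi(x)=\sum_{k\ge k_0}\sum_{j=0}^{8k-1}(\beta/2)^{j+1}v_k\,\zeta_k(\beta^{8k-j}x),$$
$$\chi(x)=\sum_{k\ge k_0}w_k\,\zeta\big(2k^3(x-a_k)\big),\qquad \xi(x)=\sum_{k\ge k_0}c_k\,\zeta_k(x).$$

For each $r$, the $C^r$ norms of the $k$-th terms of these three series are, respectively,
$$O\big(v_k(4^kk^3)^r\big),\qquad O(w_kk^{3r}),\qquad O(2^{-k}k^{3r}).$$
All three are summable in $k$. So $\psi,\chi,\xi\in C^\infty(\mathbb R)$, and their $C^1$ norms tend to 0 as $k_0\to\infty$.

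### The map

In a large square torus, which we later rescale to unit size, take disjoint copies of
$$F=(0,3)\times(-1,1)\qquad\text{and}\qquad G=(-\tfrac12,\tfrac12)\times(0,2).$$
Each has its own coordinates. Write $\{x\}$ for the representative of $x$ modulo 1 in $[-\frac12,\frac12)$. Define $T$ on five regions as follows.

| | Domain | $T(x,y)$ | Target |
|---|---|---|---|
| (a) | $(0,1)\times(-\frac12,\frac12)\subset F$ | $(\beta x,\ \beta\lvert y\rvert-\psi(x))$ | $F$ |
| (b) | $(1,\beta)\times(-\frac12,\frac12)\subset F$ | $(2x,\ 2\chi(x)-2\lvert y\rvert)$ | $F$ |
| (c) | $(2,3)\times(0,\frac12)\subset F$ | $(\{2x\},\ 2y+\xi(x/2))$ | $G$ |
| (d) | $G\cap\{y<1\}$ | $(\{2x\},\ 2y)$ | $G$ |
| (e) | $G\cap\{y>1\}$ | $(2y-2,\ 2x)$ | $F$ |

Let
$$R_k=(b_k-u_k,\,b_k+u_k)\times(-v_k,v_k)\subset F.$$
Call the rest of the torus, outside the five domains, the *reset region* $Z$. Divide $Z$ into finitely many small rectangles, and map each into $R_{k_0}$ by a homothety of ratio 2.

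Split (a) and (b) along $y=0$. Split (c) and (d) along the discontinuities of $\{2x\}$. Then all pieces are rectangles, and every branch is $C^\infty$ on a neighbourhood of its closed rectangle. For large $k_0$, each derivative is close to an isometry multiplied by $\beta$ or by 2. So $T$ is piecewise $C^\infty$ and expanding.

From now on we discard the null set of orbits that meet the boundaries of the pieces.

### Passage through a gate

Define the *gates*
$$\Gamma_k=\{(x,y)\in F:\ x\in I_k,\ |y|<\chi(x)\}.$$
A point of domain (b) outside $\bigcup_k\Gamma_k$ is mapped into $(2,3)\times(-1,0)$, which lies in $Z$.

Now let $(x,y)\in\Gamma_k$. Then $\xi(x)=c_k$. Branch (b) sends the point to $(2x,s)$, with $0<s<2w_k$. Branch (c) sends that to $(\{4x\},2^{1-k}Y)$, where
$$Y=1+\tfrac12b_{k+1}+2^k(s-w_k).$$
Since $2^k|s-w_k|<u_{k+1}/2<b_{k+1}/2$, we have $Y\in(1,2)$. So branch (d) applies exactly $k-1$ times, and then (e) applies. The resulting point $(x',y')\in F$ satisfies
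$$|x'-b_{k+1}|<u_{k+1},\qquad y'=2\{2^{k+1}x\}. \tag{19}$$

**Claim 1.** *An orbit that starts in $\Gamma_k$ and never enters $Z$ makes its next visit to domain (b) in $\Gamma_{k+1}$.*

Branch (a) multiplies the first coordinate by $\beta$. Starting from (19), it applies $8(k+1)$ times. The first coordinate is then within $4^{k+1}u_{k+1}$ of $a_{k+1}$, so it lies in $I_{k+1}$. Since the orbit avoids $Z$, the point lies in $\Gamma_{k+1}$.

**Claim 2.** *Orbits starting in $R_{k_0}$ never enter $Z$.*

Take a point of $R_k$. We show by induction that, for $0\le j\le8k$, its $j$-th iterate satisfies
$$|x-\beta^jb_k|<\beta^ju_k,\qquad |y|<(\beta/2)^jv_k .$$
For $j<8k$, such a point lies in domain (a), and $\psi(x)=(\beta/2)^{j+1}v_k$. Since $0<\beta|y|<2(\beta/2)^{j+1}v_k$, the inequalities hold for $j+1$.

By (18), after $8k$ steps we have $|x-a_k|<4^ku_k$ and $|y|<w_k=\chi(x)$. So the point lies in $\Gamma_k$. Because $2^{k+1}a_k$ is an integer, (18) and (19) give
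$$|y'|=2^{k+2}|x-a_k|<2^{3k+2}u_k=v_{k+1}.$$
Thus the orbit reaches $R_{k+1}$ without entering $Z$. The claim follows by induction on $k$.

### There is no acim

Suppose $\mu$ is an acim. Since $T(Z)\subset R_{k_0}$, Claim 2 shows that almost no point of $Z$ returns to $Z$. Poincaré recurrence gives $\mu(Z)=0$. So $\mu$-almost every orbit avoids $Z$.

Such an orbit cannot stay in (a) forever, since $x$ grows geometrically there. Nor can it stay in (d), where $y$ doubles. By the table, it therefore visits (b) infinitely often, each time in a gate. Hence $\mu(\Gamma_k)>0$ for some $k$.

By Claim 1, the index of the gate increases at every visit. So $\mu$-almost no point of $\Gamma_k$ returns to $\Gamma_k$. This contradicts Poincaré recurrence. ∎
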